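\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools,amssymb}
\usepackage[margin=1.12in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{problem}{Problem}
\theoremstyle{plain}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\J}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\numberwithin{equation}{section}

\title[A characterization of Property $(H)$]
{A Characterization of Property (H) and the Stabilized Problems of Gromov and Johnson}
\author{Claude}
\date{Autonomous unpublished manuscript}

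\begin{document}

\begin{abstract}
Property (H) of Kasparov and Yu is known to fail for $c_0$, and more
generally for Banach spaces that coarsely contain expanders. It is known
to hold when the unit sphere embeds uniformly into Hilbert space. We
close the gap between these conditions: a separable infinite-dimensional
Banach space has Property (H) if and only if it has rational Property
(H), if and only if it does not weakly contain expanders. The defining
map can then be chosen $\frac12$-H\"older. We also prove the following.
\begin{enumerate}
\item[(1)] There is a space with Property (H) whose unit sphere does not
embed uniformly into Hilbert space.
\item[(2)] For every finite-dimensional normed space, the least
Lipschitz constants in the stabilized sphere problems of Gromov and
Johnson agree, up to absolute factors, with a nonlinear spectral gap
constant of the space. The same holds for H\"older constants with
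exponent in $[\frac12,1]$.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper determines which Banach spaces have Property~$(H)$. The
answer is that expanders are the only obstruction. The construction
behind this answer is finite-dimensional and quantitative, and it also
solves the stabilized sphere problems of Gromov and Johnson for every
norm, up to absolute constants.

\subsection{The Kasparov--Yu property}

Spaces are real, $B_X$ and $S_X$ are the closed unit ball and the unit
sphere of $X$, and $|\cdot|$ is a Hilbert norm. The letters $C,c$ stand
for positive absolute constants, which may change from line to line. We
write $\Lip_\theta(f)$ for the least $L$ such that
$d(f(x),f(y))\le L\,d(x,y)^\theta$ for all $x,y$. By a \emph{paving} we
mean an increasing sequence of finite-dimensional subspaces with dense
union.

\begin{definition}[\cite{KY}]
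A separable infinite-dimensional Banach space $X$ has
\emph{Property~$(H)$} if there are pavings $(V_k)$ of $X$ and $(H_k)$ of
$\ell_2$, with $\dim V_k=\dim H_k\ge2$, and a uniformly continuous map
$\psi:\bigcup_kS_{V_k}\to S_{\ell_2}$ which sends each $S_{V_k}$ to
$S_{H_k}$ with degree one. If the degrees are only required to be
nonzero, $X$ has \emph{rational Property~$(H)$}.
\end{definition}

Kasparov and Yu proved the strong Novikov conjecture for countable
groups that coarsely embed into a space with Property~$(H)$, and asked
whether $c_0$ is such a space. L.~Cheng, Q.~Cheng and Y.~Wang
\cite{CCW} showed that $c_0$ fails even the rational property.
Independently, Braga, Gartland, Lancien, Motakis, Perneck\'a and
Schlumprecht \cite{BGLMPS} showed that every space which coarsely
contains expanders fails it. By a recent example of L.~Cheng and Liu
\cite{CL}, such a space can have finite cotype. In the positive
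direction, Property~$(H)$ holds for separable Banach lattices of finite
cotype \cite{CW}. More generally, Q.~Cheng, Y.~Wang and Zhang \cite{CWZ}
proved that it holds whenever $S_X$ embeds uniformly into Hilbert space.
These results leave the following questions.

\begin{problem}\label{prob:H}
Which Banach spaces have Property~$(H)$? Is it equivalent to rational
Property~$(H)$? Is it equivalent to uniform embeddability of the unit
sphere into Hilbert space?
\end{problem}

An \emph{expander sequence} is a sequence of finite graphs $G_n$ of
uniformly bounded degree, with $|G_n|\to\infty$, for which there is
$h>0$ such that at least $h|A|$ edges leave each set $A$ of at most half
of the vertices. A space $X$ \emph{weakly contains expanders} if there
are an expander sequence and $1$-Lipschitz maps $f_n:G_n\to X$ with
\[
 \lim_{n\to\infty}\ \sup_{a\in X}
 \frac{|\{i\in G_n:\|f_n(i)-a\|\le r\}|}{|G_n|}=0
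 \qquad\text{for every }r>0.
\]

By a \emph{chain} we mean a stochastic matrix $P=(p_{ij})$ on a finite
set $I$ with at least two elements, reversible with respect to a
probability vector $\pi$ with positive entries. For $f:I\to X$ and
$s\ge1$, put
\[
 D_s(f)=\sum_{i,j}\pi_i\pi_j\|f(i)-f(j)\|^s,
 \qquad
 \En_s(f)=\sum_{i,j}\pi_ip_{ij}\|f(i)-f(j)\|^s.
\]
The spectral gap $\gamma_P$ is the largest number such that
$\gamma_PD_2(f)\le\En_2(f)$ for all real-valued $f$. For
$\frac12\le\theta\le1$ and $X\ne\{0\}$, let $K_\theta(X)\in[1,\infty]$
be the least $K$ such that
\begin{equation}\label{eq:K}
 \gamma_P\,D_{2\theta}(f)\le K^2\,\En_{2\theta}(f)
 \qquad\text{for all chains and all }f:I\to X.
\end{equation}
Constants of this kind were studied by Naor \cite{Naor14,Naor21}. Our
main result answers the first two questions in Problem~\ref{prob:H}.

\begin{theorem}\label{thm:main}
For a separable infinite-dimensional Banach space $X$, the following are
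equivalent.
\begin{enumerate}
\item $X$ has Property~$(H)$.
\item $X$ has rational Property~$(H)$.
\item $X$ does not weakly contain expanders.
\item $K_{1/2}(X)<\infty$.
\item There are a paving $(V_k)$ of $X$ and homeomorphisms
$F_k:S_{V_k}\to S_{\ell_2^{\dim V_k}}$ with a common modulus of uniform
continuity.
\end{enumerate}
In this case the map $\psi$ in \textup{(1)} can be defined on all of
$S_X$, and $\psi$ and all $F_k$ can be chosen with
$\Lip_{1/2}\le CK_{1/2}(X)$. This bound is optimal up to the value of
$C$, and for $X=\ell_1$ the exponent $\frac12$ cannot be increased.
\end{theorem}

The implication (2)$\Rightarrow$(3) is essentially the theorem of
\cite{BGLMPS}, whose proof applies to weak embeddings. What is new is
the converse. It gives permanence properties which are not visible from
the definition.

\begin{corollary}\label{cor:permanence}
Let $X$ and $Y$ be separable infinite-dimensional Banach spaces, where
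$X$ has Property~$(H)$. Then $Y$ has Property~$(H)$ in each of the
following cases:
\begin{enumerate}
\item[(a)] $Y$ is a subspace of $X$, or is finitely representable in $X$;
\item[(b)] $Y$ coarsely embeds into $X$;
\item[(c)] $S_Y$ uniformly embeds into $X$;
\item[(d)] $X$ is a subspace of $Y$, and $Y/X$ is finite-dimensional or
has Property~$(H)$.
\end{enumerate}
\end{corollary}

Case (c) with $X=\ell_2$ is the theorem of \cite{CWZ}. The next result
shows that Theorem~\ref{thm:main} covers strictly more spaces, and gives
a negative answer to the last question in Problem~\ref{prob:H}.

\begin{theorem}\label{thm:example}
There is a separable Banach space $\J$ with Property~$(H)$ whose unit
sphere does not embed uniformly into any Hilbert space.
\end{theorem}

Two refinements of Theorem~\ref{thm:main} are not proved here. We do not
know whether ``weakly'' can be replaced by ``coarsely'' in (3). We also
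do not know whether the homeomorphisms in (5) can be chosen to extend
one another. Thus (1) refers to the degree-one definition above, which
is the one used in \cite{BGLMPS,CWZ} and allowed in \cite{KY,CCW}.

\subsection{The problems of Gromov and Johnson for arbitrary norms}

Gromov \cite{Gromov} asked for the least Lipschitz constant of a map
$S_{\ell_\infty^n}\to S_{\ell_2^n}$ of nonzero degree, with or without
an auxiliary Euclidean sphere. Johnson asked the corresponding question
for homeomorphisms; see \cite{CCW}, where these constants are shown to
be asymptotic to $\frac12\log n$. For a normed space $E$ of dimension
$n\ge2$, define
\begin{align*}
 \mu^{\mathrm{st}}_\theta(E)&=\inf_{m\ge1,\ r>0}\
 \inf\{\Lip_\theta(F):F:S_E\times rS_{\ell_2^{m+1}}\to S_{\ell_2^{n+m}},\
 \deg F\ne0\},\\
 \lambda^{\mathrm{st}}_\theta(E)&=\inf_{m\ge1}\
 \inf\{\Lip_\theta(F):F:S_{E\oplus\ell_2^m}\to S_{\ell_2^{n+m}}
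 \text{ is a homeomorphism}\}.
\end{align*}
The product and the direct sum carry the maximum metric.

\begin{theorem}\label{thm:finite}
For every normed space $E$ of dimension $n\ge2$ and every
$\theta\in[\frac12,1]$,
\[
 cK_\theta(E)\le\mu^{\mathrm{st}}_\theta(E)\le CK_\theta(E),
 \qquad
 cK_\theta(E)\le\lambda^{\mathrm{st}}_\theta(E)\le CK_\theta(E).
\]
For $\theta=\frac12$, both quantities are at most $C\sqrt{\log n}$, and
for $E=\ell_\infty^n$ they are at least $c\sqrt{\log n}$.
\end{theorem}

The theorem does not recover the sharp factor $\frac12$ of \cite{CCW}
for the cube, and its upper bounds use the stabilization.

\subsection{Outline of the proofs}

By Naor's duality \cite{Naor14}, the inequality \eqref{eq:K} provides,
for each probability measure on $E$, a H\"older map into Hilbert space
that separates most pairs of points. This map depends on the measure,
and Theorem~\ref{thm:example} shows that in general no single map
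separates all pairs. Our main step is to use these maps adaptively. We
add Euclidean variables $w_1,\dots,w_T$ and take as $t$-th coordinate a
Hilbert-valued map of $x\in E$ minus $w_t$, the map being selected from
$w_1,\dots,w_{t-1}$ by the multiplicative weights rule \cite{FS}. The
system is triangular, hence invertible, and a regret bound shows that it
locates every $x$. Spectral gaps and multiplicative weights were
combined for another purpose, nearest neighbor search, in \cite{ANNRW}.

Stabilization by Euclidean variables was used by Dranishnikov \cite{Dr}
and in \cite{CWZ}, in both cases starting from an embedding into Hilbert
space. We take two further devices from \cite{CWZ}: a Gaussian-type
kernel that folds a large Euclidean factor into a bounded one, and the
pasting of H\"older extensions on disjoint caps. The lower bounds use
the centering argument of \cite{CCW}.

Section~\ref{sec:spectral} relates $K_\theta$ to expanders and to
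degree. Section~\ref{sec:adaptive} contains the adaptive construction,
and Section~\ref{sec:discs} turns it into maps between spheres and
proves Theorem~\ref{thm:finite}. Theorem~\ref{thm:main} and its
corollary are proved in Section~\ref{sec:H}, and
Theorem~\ref{thm:example} in Section~\ref{sec:example}.

\section{Spectral gaps, expanders and degree}\label{sec:spectral}

This section proves the equivalence of (3) and (4) in
Theorem~\ref{thm:main}, together with all the lower bounds. We write
$\E$ for the average with respect to $\pi$. The inequality
$\gamma_PD_2\le\En_2$ extends coordinatewise to Hilbert-valued maps.
Applying it to indicators of level sets and integrating gives
\begin{equation}\label{eq:L1}
 \gamma_PD_1(g)\le\En_1(g)\qquad(g:I\to\R).
\end{equation}
Hence $K_{1/2}$ equals $1$ for subspaces of $L_1$, and it is finite for
finite-dimensional spaces. We shall also use
$\E\|f-\E f\|\le D_1(f)\le2\E\|f-a\|$ for $a\in X$, and
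\begin{equation}\label{eq:radial}
 \left\|\frac{x}{\|x\|}-\frac{y}{\|y\|}\right\|
 \le\frac{2\|x-y\|}{\max\{\|x\|,\|y\|\}}\qquad(x,y\ne0).
\end{equation}

\subsection{From chains to expanders}

The next lemma combines standard operations on graphs: powering,
pruning and the replacement product. See \cite{HLW} for background.

\begin{lemma}\label{lem:expanders}
For a normed space $X$, the following are equivalent:
\begin{enumerate}
\item[(a)] $K_{1/2}(X)<\infty$;
\item[(b)] there is $A$ such that $D_1(f)\le A\,\En_1(f)$ for all chains
with $\gamma_P\ge\frac12$ and all $f:I\to X$;
\item[(c)] $X$ does not weakly contain expanders.
\end{enumerate}
\end{lemma}

\begin{proof}
(b)$\Rightarrow$(a). Let $0<\gamma_P\le2$ and
$t=\lceil2/\gamma_P\rceil\le4/\gamma_P$. The chain
$((\mathrm{Id}+P)/2)^t$ has gap at least
$1-(1-\gamma_P/2)^t\ge\frac12$. By the triangle inequality, its energy
$\En_1(f)$ is at most $t/2$ times that of $P$. Thus
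$K_{1/2}(X)^2\le2A$.

(a)$\Rightarrow$(c). Given an expander sequence of degree at most $d$,
take $\pi$ uniform and $p_{ij}=1/d$ for adjacent $i,j$, with the
remaining mass on the diagonal. By Cheeger's inequality the gaps are
bounded below. Hence $D_1(f_n)$ is bounded for $1$-Lipschitz maps $f_n$,
and some ball of bounded radius contains the images of half of the
vertices.

(c)$\Rightarrow$(b). Suppose that (b) fails. Given $R$, choose a chain
with $\gamma_P\ge\frac12$ and a map $f$ with $\En_1(f)\le\frac1{100}$
and $D_1(f)\ge R$. Put $q_{ij}=\pi_ip_{ij}$. Let $q'_{ij}=q_{ij}$ if
$\|f(i)-f(j)\|\le1$, and $q'_{ij}=0$ otherwise. The discarded weight is
at most $\frac1{100}$. Write $q(U,U')=\sum_{i\in U,j\in U'}q_{ij}$, and
similarly for $q'$. The spectral gap gives
$q(U,U^c)\ge\frac12\pi(U)\pi(U^c)$.

Among the sets $U$ with $\pi(U)\le\frac23$ and
$q'(U,U^c)\le\pi(U)/12$, choose one of maximal measure. Then
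$\pi(U)/6\le\pi(U)/12+\frac1{100}$, so $\pi(U)<\frac16$. Put
$I'=I\setminus U$. If $B\subset I'$ and $0<\pi(B)\le\pi(I')/2$, then
$\pi(U\cup B)\le\frac23$, and maximality yields
\begin{equation}\label{eq:pruned}
 q'(B,I'\setminus B)\ge\pi(B)/12.
\end{equation}

There is $h_0>0$ such that $3$-regular graphs with expansion $h_0$ exist
on every large even number of vertices \cite{Bollobas}. Let $N\ge R$ be
large. Replace each $i\in I'$ by such a graph on
$2\lceil N\pi_i/2\rceil$ vertices, called its cloud. Join the clouds of
$i\ne j$ by $\lfloor Nq'_{ij}\rfloor$ edges, all these new edges being
pairwise disjoint. This is possible because $\sum_jq'_{ij}\le\pi_i$. The
resulting graph $G$ has degree at most four. The map sending the cloud
of $i$ to $f(i)$ is $1$-Lipschitz on $G$.

Let $\partial$ denote the edge boundary. For large $N$,
\eqref{eq:pruned} gives $\min\{|T|,|T^c|\}\le13|\partial T|$ for every
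union $T$ of clouds. Given any vertex set $S$, let $T$ be the union of
the clouds in which $S$ has a majority. Then
$|S\triangle T|\le|\partial S|/h_0$ and
$|\partial T|\le|\partial S|+|S\triangle T|$. Therefore
$\min\{|S|,|S^c|\}\le(13+14/h_0)|\partial S|$.

Finally, fix $a\in X$ and $r<R/2$, and put $g=\|f-a\|$. Then
$\E g\ge R/2$, while \eqref{eq:L1} gives
\[
 \pi\{g\le r\}\,(\E g-r)\le D_1(g)\le2\En_1(f)\le1.
\]
For large $N$, the proportion of vertices of $G$ sent within distance
$r$ of $a$ is thus at most $2\pi\{g\le r\}\le2/(R/2-r)$. Letting
$R\to\infty$ shows that (c) fails.
\end{proof}

\subsection{Lower bounds from nonzero degree}

We apply the centering argument of \cite[Section~2]{CCW} to an extension
that is homogeneous of degree $\theta$.

\begin{lemma}\label{lem:lower}
Let $E$ be a normed space of dimension $n\ge2$. Let $Y$ be a closed
connected oriented $m$-manifold, possibly a point, and let
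$F:S_E\times Y\to S_{\ell_2^{n+m}}$ be continuous with nonzero degree.
Suppose that $\theta\in[\frac12,1]$, $\eps\ge0$ and
\[
 |F(u,y)-F(v,y)|^2\le\eps+L^2\|u-v\|^{2\theta}
 \qquad(u,v\in S_E,\ y\in Y).
\]
Then for every chain with $\gamma_P\ge\eps$ and every $f:I\to E$,
\[
 \gamma_PD_{2\theta}(f)\le4(1+4L^2)\,\En_{2\theta}(f).
\]
If $\eps=0$, then $K_\theta(E)\le5L$.
\end{lemma}

\begin{proof}
Put $Q(x,y)=\|x\|^\theta F(x/\|x\|,y)$ and $Q(0,y)=0$. For $u,v\in S_E$
and $s,t\ge0$,
\[
 |Q(su,y)-Q(tv,y)|^2=(s^\theta-t^\theta)^2+(st)^\theta|F(u,y)-F(v,y)|^2.
\]
By \eqref{eq:radial}, it follows that
\begin{equation}\label{eq:Q}
 |Q(x,y)-Q(x',y)|^2\le(1+4L^2)\|x-x'\|^{2\theta}
 +\tfrac\eps2\bigl(\|x\|^{2\theta}+\|x'\|^{2\theta}\bigr).
\end{equation}
Let $A(a,y)=\E\,Q(f+a,y)$. As $r\to\infty$, we have
$r^{-\theta}A(ru,y)\to F(u,y)$ uniformly on $S_E\times Y$. For large $r$
the normalization of $A(ru,y)$ is therefore homotopic to $F$. A map of
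nonzero degree does not extend over $B_E\times Y$, so $A(a,y)=0$ for
some $a$ and $y$.

For these $a,y$, put $h=Q(f+a,y)$ and $M=\E\|f+a\|^{2\theta}$. Since
$\E h=0$, we have $D_2(h)=2M$, and \eqref{eq:Q} gives
\[
 2\gamma_PM\le\En_2(h)\le(1+4L^2)\En_{2\theta}(f)+\eps M.
\]
As $D_{2\theta}(f)\le4M$, the first assertion follows.

If $\eps=0$, then $L\ge1$. Otherwise $F(u,y)$ and $F(u_0,y)$ would never
be antipodal, and $F$ would be homotopic to a map factoring through $Y$.
Hence $K_\theta(E)^2\le20L^2$.
\end{proof}

\section{Adaptive Hilbert coordinates}\label{sec:adaptive}

We now pass from the inequality \eqref{eq:K} to diffeomorphisms.
Throughout this section, $E$ is a normed space of finite dimension
$n\ge1$, $\theta\in[\frac12,1]$, and $K=K_\theta(E)<\infty$. Fix a
finite set $\Omega\subset E$ with at least two points, and let $\Delta$
be the simplex of probability measures on $\Omega$. For $\mu\in\Delta$
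and $x\in\Omega$, put
\[
 b(\mu)=\sum_{x\in\Omega}\mu_xx,
 \qquad
 \rho_x(\mu)=\frac{\|x-b(\mu)\|^{2\theta}}{2K^2}.
\]

\subsection{One measure at a time}

The first lemma is Naor's duality \cite{Naor14}, arranged so that the
map depends smoothly on the measure.

\begin{lemma}\label{lem:duality}
For every $\eps>0$ there are $N$ and a smooth map
$\Phi:E\times\Delta\to\R^N$ such that, for all $\mu\in\Delta$ and
$w\in\R^N$,
\begin{equation}\label{eq:duality}
 \Lip_\theta\Phi(\,\cdot\,,\mu)\le1,
 \qquad
 \sum_{x\in\Omega}\mu_x|\Phi(x,\mu)-w|^2
 \ge\sum_{x\in\Omega}\mu_x\rho_x(\mu)-\eps.
\end{equation}
\end{lemma}

\begin{proof}
Write $d(x,y)=\|x-y\|^{2\theta}$. First let $\mu$ be a fully supported
probability measure on a finite set $S\supset\Omega$. The kernels
$\kappa(x,y)=|g(x)-g(y)|^2$ of Hilbert-valued maps $g$ on $S$ form a
closed convex cone. Let $M$ be the maximum of
$\sum\mu_x\mu_y\kappa(x,y)$ over this cone, subject to
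$\kappa(x,y)\le d(x,y)$ for $x\ne y$. The kernel $0$ is strictly
feasible. Hence there are Lagrange multipliers $c_{xy}=c_{yx}\ge0$,
$x\ne y$, such that
\[
 \sum\mu_x\mu_y\kappa(x,y)+\sum c_{xy}\bigl(d(x,y)-\kappa(x,y)\bigr)\le M
\]
on the whole cone. By homogeneity,
\[
 \sum\mu_x\mu_y\kappa(x,y)\le\sum c_{xy}\kappa(x,y),
 \qquad
 \sum c_{xy}d(x,y)\le M.
\]
For large $s$, the numbers $p_{xy}=c_{xy}/(s\mu_x)$ are the off-diagonal
entries of a chain that is reversible with respect to $\mu$. By the
first inequality, its gap is at least $1/s$. Applying \eqref{eq:K} to
the inclusion $S\to E$ gives $\sum\mu_x\mu_yd(x,y)\le K^2M$. Thus some
$g$ on $S$ satisfies
\begin{equation}\label{eq:average}
 \Lip_\theta(g)\le1,
 \qquad
 \sum\mu_x\mu_y|g(x)-g(y)|^2\ge K^{-2}\sum\mu_x\mu_yd(x,y).
\end{equation}

Now fix $\mu\in\Delta$. Normalize $g$ to vanish at one point of
$\Omega$, and take limits of Gram matrices. This gives
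\eqref{eq:average} for $\mu$ on every finite set $S\supset\Omega$. A
diagonal argument then gives it on a countable dense set containing
$\Omega$, and hence on $E$. After projecting onto the span of
$g(\Omega)$, we may assume that $g$ has finite-dimensional range. Since
$2\theta\ge1$, Jensen's inequality gives
\[
 \min_w\sum\mu_x|g(x)-w|^2
 =\frac12\sum\mu_x\mu_y|g(x)-g(y)|^2\ge\sum\mu_x\rho_x(\mu).
\]
Mollification preserves the bound $\Lip_\theta(g)\le1$. We obtain a
smooth $g$ for which the last inequality holds with error less than
$\eps$, at $\mu$ and therefore near $\mu$.

Cover $\Delta$ by finitely many such neighborhoods, with maps
$g_1,\dots,g_l$. Choose smooth functions $\phi_k$ supported in them with
$\sum\phi_k^2=1$ on $\Delta$. Then
$\Phi(x,\mu)=(\phi_k(\mu)g_k(x))_{k\le l}$ satisfies \eqref{eq:duality}.
\end{proof}

\subsection{All points at once}

The next proposition is the main step of the paper. It replaces the
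average over $x$ in \eqref{eq:duality} by an estimate at every point of
$\Omega$, with no loss in the H\"older constant.

\begin{proposition}\label{prop:adaptive}
For every $\eps>0$ there are $m\ge1$ and smooth maps
$Z:E\times\R^m\to\R^m$ and $a:\R^m\to E$ with the following properties.
\begin{enumerate}
\item[(i)] The map $(x,w)\mapsto(x,Z(x,w))$ is a diffeomorphism of
$E\times\R^m$.
\item[(ii)] $\Lip_\theta Z(\,\cdot\,,w)\le1$ for every $w\in\R^m$.
\item[(iii)] For all $x\in\Omega$ and $w\in\R^m$,
\[
 |Z(x,w)|^2\ge\frac{\|x-a(w)\|^{2\theta}}{2K^2}-3\eps.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\Phi$ from Lemma~\ref{lem:duality}. Choose smooth functions
$\tilde\rho_x$ on $\Delta$ with
$\rho_x-2\eps\le\tilde\rho_x\le\rho_x-\eps$, and put
\[
 u(x,\mu,w)=|\Phi(x,\mu)-w|^2-\tilde\rho_x(\mu)
 \qquad(x\in\Omega,\ \mu\in\Delta,\ w\in\R^N).
\]
By \eqref{eq:duality}, $\sum_x\mu_xu(x,\mu,w)\ge0$ for all $\mu$ and
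$w$. Fix a closed ball in $\R^N$ containing $\Phi(\Omega\times\Delta)$,
and let $\bar w$ be its nearest point to $w$. Then
$u(x,\mu,w)\ge u(x,\mu,\bar w)$, and $|u(x,\mu,\bar w)|\le A$ for some
$A$ independent of $x,\mu,w$. Choose $\eta>0$ with $\eta A\le1$ and
$\eta A^2\le\eps/2$. Since $e^{-s}\le1-s+s^2$ for $|s|\le1$,
\begin{equation}\label{eq:potential}
 \sum_x\mu_xe^{-\eta u(x,\mu,w)}
 \le\sum_x\mu_xe^{-\eta u(x,\mu,\bar w)}\le e^{\eta^2A^2}.
\end{equation}

Choose an integer $T\ge2\log|\Omega|/(\eta\eps)$ and put $m=NT$. For
$w=(w_1,\dots,w_T)\in(\R^N)^T$, define $\mu^1,\dots,\mu^T\in\Delta$
recursively by
\[
 \mu^t_x=\frac1{W_{t-1}}\exp\Bigl(-\eta\sum_{s<t}u(x,\mu^s,w_s)\Bigr),
\]
where $W_{t-1}$ is the normalizing sum. Thus $W_0=|\Omega|$, and $\mu^t$
is a smooth function of $w_1,\dots,w_{t-1}$. Set
\[
 Z(x,w)=\frac1{\sqrt T}\bigl(\Phi(x,\mu^t)-w_t\bigr)_{t=1}^T,
 \qquad
 a(w)=\frac1T\sum_{t=1}^Tb(\mu^t).
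\]

Given $x\in E$, the equation $Z(x,w)=z$ has the unique solution
$w_t=\Phi(x,\mu^t)-\sqrt T\,z_t$, computed successively for
$t=1,\dots,T$. It depends smoothly on $(x,z)$, which proves (i). The
measures $\mu^t$ do not depend on $x$, so (ii) follows from
\eqref{eq:duality}.

By \eqref{eq:potential}, $W_t\le e^{\eta^2A^2}W_{t-1}$ for
$1\le t\le T$. Each term of the sum $W_T$ is therefore at most
$|\Omega|e^{T\eta^2A^2}$. Hence, for every $x\in\Omega$,
\[
 \frac1T\sum_{t=1}^Tu(x,\mu^t,w_t)
 \ge-\frac{\log|\Omega|}{\eta T}-\eta A^2\ge-\eps.
\]
Consequently $|Z(x,w)|^2\ge\frac1T\sum_t\rho_x(\mu^t)-3\eps$, and (iii)
follows from the convexity of $\|\cdot\|^{2\theta}$.
\end{proof}

Shifting $x$ by $a(w)$ now gives a diffeomorphism under which a whole
Euclidean unit ball comes from points with $\|x\|\le1$.

\begin{lemma}\label{lem:long}
There are $m\ge1$, $r>0$ and a smooth embedding $z\mapsto(x(z),w(z))$ of
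$B_{\ell_2^{n+m}}$ into $B_E\times rB_{\ell_2^m}$ such that
\begin{equation}\label{eq:long}
 |z-z'|\le10K\|x(z)-x(z')\|^\theta+|w(z)-w(z')|.
\end{equation}
\end{lemma}

\begin{proof}
Fix a linear isomorphism $U:E\to\ell_2^n$ of norm at most one, and
define $\delta$ by $\delta^\theta=1/(8K)$. Note that $\delta\le\frac18$.
Apply Proposition~\ref{prop:adaptive} with $3\eps=1/(16K^2)$, taking for
$\Omega$ a finite $\delta$-net of $U^{-1}(B_{\ell_2^n})$. The map
\[
 h(x,w)=\bigl(U(x+a(w)),\ 8K\,Z(x+a(w),w)\bigr)
\]
is a diffeomorphism of $E\times\R^m$ onto $\ell_2^{n+m}$.

Suppose that $|h(x,w)|\le1$. Then $x+a(w)$ is within $\delta$ of some
$y\in\Omega$. By (ii), $|Z(y,w)|\le1/(8K)+\delta^\theta=1/(4K)$. By
(iii), $\|y-a(w)\|^{2\theta}\le\frac14$, and so
$\|x\|\le\frac12+\delta\le1$. The compact set
$h^{-1}(B_{\ell_2^{n+m}})$ therefore lies in
$B_E\times r_0B_{\ell_2^m}$ for some $r_0$. On this product, (ii) gives
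\[
 |h(x,w)-h(x',w)|\le\|x-x'\|+8K\|x-x'\|^\theta\le10K\|x-x'\|^\theta.
\]
There the smooth map $h$ is also Lipschitz in $w$, with some constant
$L\ge1$. Restrict $h^{-1}$ to the unit ball and multiply its second
component by $L$.
\end{proof}

\section{Expanding discs and maps between spheres}\label{sec:discs}

The radius $r$ in Lemma~\ref{lem:long} is not controlled. We remove it
at the cost of further dimensions, and then convert the resulting disc
into maps between spheres.

\subsection{Folding the Euclidean factor}

The following is a flat version of the tube construction in
\cite[Section~2]{CWZ}.

\begin{lemma}\label{lem:fold}
For all $m\ge1$ and $r>0$ there are $M$ and a smooth embedding
$\Lambda:rB_{\ell_2^m}\times\frac1{16}B_{\ell_2^M}\to2B_{\ell_2^{m+M}}$
such that
\begin{equation}\label{eq:fold}
 \min\{|w-w'|+|u-u'|,1\}\le16|\Lambda(w,u)-\Lambda(w',u')|.
\end{equation}
\end{lemma}

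\begin{proof}
Take an integer $k\ge4r^2$. Let $\xi\in\R^m$ be a random vector with
independent coordinates, each a sum of $k$ independent uniform signs
divided by $\sqrt k$. Put $j(w)=e^{i\langle w,\xi\rangle}$. This is a
unit vector in the complex $L_2$ space of a finite probability space,
which we regard as a real space $\ell_2^M$. The second moment of
$\langle v,\xi\rangle$ is $|v|^2$, and its fourth moment is at most
$3|v|^4$. Hence $Dj(w)$ is an isometry and
$\|Dj(w)-Dj(w')\|\le2|w-w'|$. For $|w|,|w'|\le r$ and $t=|w-w'|$,
\[
 \langle j(w),j(w')\rangle
 =\prod_{l=1}^m\cos^k\frac{w_l-w'_l}{\sqrt k}\le e^{-t^2/2},
\]
so $|j(w)-j(w')|\ge\frac12\min\{t,1\}$. Define
\[
 \Lambda(w,u)=\bigl(Dj(w)^*u,\ j(w)+u\bigr).
\]
Clearly $|\Lambda|\le2$ on the given domain.

Write $\Lambda(w,u)-\Lambda(w',u')=(\alpha,\beta)$, and let $\delta$ be
its norm. To prove \eqref{eq:fold} we may assume that
$\delta\le\frac1{16}$. Then $|j(w)-j(w')|\le\frac3{16}$, so
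$t\le\frac38$. Put $A=Dj(w)$ and $A'=Dj(w')$. By Taylor's formula,
$j(w)-j(w')=A(w-w')+\sigma$ with $|\sigma|\le t^2$. Since
$A^*A=\mathrm{Id}$,
\[
 w-w'=A^*\beta-\alpha-A^*\sigma+(A-A')^*u'.
\]
Thus $t\le2\delta+t^2+t/8\le2\delta+t/2$. This gives $t\le4\delta$ and
$|u-u'|\le|\beta|+t\le5\delta$, proving \eqref{eq:fold}. The same
inequality shows that $\Lambda$ and its differential are injective.
\end{proof}

\begin{proposition}\label{prop:disc}
Let $E$ be a normed space of dimension $n\ge1$, let
$\theta\in[\frac12,1]$, and suppose that $K=K_\theta(E)<\infty$. For
some $m\ge1$ there is a smooth embedding
$\Theta:B_{\ell_2^{n+m}}\to B_{E\oplus\ell_2^m}$ such that
\[
 |z-z'|\le CK\|\Theta(z)-\Theta(z')\|^\theta.
\]
\end{proposition}

\begin{proof}
With the maps of Lemmas~\ref{lem:long} and~\ref{lem:fold}, put
\[
 \Theta(z,u)=\bigl(x(z),\ \tfrac12\Lambda(w(z),u/16)\bigr)
\]
on the unit ball of $\ell_2^{n+m+M}$. Let
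$d=\|\Theta(z,u)-\Theta(z',u')\|$. If $d<\frac1{32}$, then
\eqref{eq:long} and \eqref{eq:fold} give
$|z-z'|+|u-u'|\le10Kd^\theta+512d$. Otherwise
$|(z,u)-(z',u')|\le2\le64d$. Since $d\le2$, we have $d\le2d^\theta$, and
the proposition follows with $m+M$ in place of $m$.
\end{proof}

\subsection{From discs to spheres}

We use the disc theorem in the following form: a smooth embedding of a
closed hemisphere of a Euclidean sphere into that sphere extends to a
diffeomorphism of the sphere; see \cite{Palais} or
\cite[Chapter~8, Theorem~3.1]{Hirsch}.

\begin{lemma}\label{lem:sphere}
Let $V$ be a normed space of dimension $N+1\ge3$, and let $u\in S_V$ and
$\xi\in S_{V^*}$ satisfy $\xi(u)=1$. Let $\theta\in[\frac12,1]$, and let
$\Theta:B_{\ell_2^N}\to B_{\ker\xi}$ be a smooth embedding with
$|z-z'|\le L\|\Theta(z)-\Theta(z')\|^\theta$. Then there are maps
$F,\beta:S_V\to S_{\ell_2^{N+1}}$ with $\Lip_\theta\le CL$ such that $F$
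is a homeomorphism, $\beta$ has degree $\pm1$, and $\beta(v)=e_1$
whenever $\|v-u\|\ge\frac18$.
\end{lemma}

\begin{proof}
Note that $L\ge1$. Let $s\in[0,\pi]$ be the angle from $-e_1$ on
$S_{\ell_2^{N+1}}$, and put $D=\{s\le\pi/2\}$ and $D'=\{s\ge\pi/2\}$. We
identify $B_{\ell_2^N}$ with $D$ by stereographic projection, which
distorts distances by a factor of at most two. Define
$\Gamma:D\to S_V$ by
\[
 \Gamma(z)=\frac{u+\Theta(z)/20}{\|u+\Theta(z)/20\|}.
\]
Then $\|\Gamma(z)-u\|\le\frac1{10}$, $\xi(\Gamma(z))\ge\frac{20}{21}$
and $u+\Theta(z)/20=\Gamma(z)/\xi(\Gamma(z))$. It follows that
$\|\Theta(z)-\Theta(z')\|\le60\|\Gamma(z)-\Gamma(z')\|$, so
$\Lip_\theta(\Gamma^{-1})\le CL$. Identify $S_V$ radially with a
Euclidean sphere in $V$. Then $\Gamma$ is a smooth embedding, and by the
disc theorem it extends to a bi-Lipschitz homeomorphism
$\bar\Gamma:S_{\ell_2^{N+1}}\to S_V$. The constants of this extension
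are not controlled.

For $0\le\eps\le1$, let $\tau_\eps$ be the self-map of
$S_{\ell_2^{N+1}}$ which preserves each meridian and changes the angle
$s$ by the piecewise linear function with values $0,\pi-\eps,\pi$ at
$0,\pi/2,\pi$. It is $C$-Lipschitz on $D$ and $C\eps$-Lipschitz on $D'$,
and it is a homeomorphism if $\eps>0$. Put
$F_\eps=\tau_\eps\circ\bar\Gamma^{-1}$. On $\bar\Gamma(D)$ we have
$\Lip_\theta(F_\eps)\le CL$. On $\bar\Gamma(D')$ we have
$\Lip_\theta(F_\eps)\le1$ once $\eps$ is small enough.

Let $v\in\bar\Gamma(D)$ and $v'\in\bar\Gamma(D')$. If $\|v-v'\|\ge1$,
the required estimate is trivial. Otherwise the radial projection of the
segment $[v,v']$ to $S_V$ meets $\bar\Gamma(D\cap D')$. By
\eqref{eq:radial}, the meeting point is within $2\|v-v'\|$ of both $v$
and $v'$. Hence $\Lip_\theta(F_\eps)\le CL$ on $S_V$ for all small
$\eps\ge0$. Take $\beta=F_0$, and $F=F_\eps$ with $\eps>0$ small. These
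maps are homotopic, so $\deg\beta=\pm1$.
\end{proof}

\subsection{Proof of the finite-dimensional theorem}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
The lower bound for $\mu^{\mathrm{st}}_\theta(E)$ is
Lemma~\ref{lem:lower} with $Y=rS_{\ell_2^{m+1}}$. For
$\lambda^{\mathrm{st}}_\theta(E)$, apply that lemma to $E\oplus\ell_2^m$
with $Y$ a point, and use $K_\theta(E)\le K_\theta(E\oplus\ell_2^m)$.

For the upper bounds, choose $u\in S_E$ with a norming functional $\xi$,
and put $E_0=\ker\xi$. Proposition~\ref{prop:disc} gives an embedding
$\Theta$ of $B_{\ell_2^{n-1+m}}$ into $B_{E_0}\times B_{\ell_2^m}$ with
constant $CK_\theta(E)$. Lemma~\ref{lem:sphere} for
$V=E\oplus\ell_2^m$ then gives
$\lambda^{\mathrm{st}}_\theta(E)\le CK_\theta(E)$.

Next apply the formula for $\Gamma$ separately to the two components of
$\Theta$, viewing $\ell_2^m$ as a hyperplane of $\ell_2^{m+1}$. This
gives an embedding $\Gamma:D\to S_E\times S_{\ell_2^{m+1}}$ with
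$\Lip_\theta(\Gamma^{-1})\le CK_\theta(E)$. By invariance of domain, the
boundary of $\Gamma(D)$ is $\Gamma(\partial D)$. Define a map to
$S_{\ell_2^{n+m}}$ as $\tau_0\circ\Gamma^{-1}$ on $\Gamma(D)$ and as
$e_1$ elsewhere. It is a homeomorphism over the complement of $e_1$, so
its degree is $\pm1$. The segment argument above, applied in both
factors at once, bounds its H\"older constant by $CK_\theta(E)$. Thus
$\mu^{\mathrm{st}}_\theta(E)\le CK_\theta(E)$, already with $r=1$.

Finally, Naor's average John theorem \cite[Theorem~1]{Naor21} states
that for every probability measure $\mu$ on $E$ there is $g:E\to\ell_2$
with $\Lip_{1/2}(g)\le C\sqrt{\log n}$ and
$\iint|g(x)-g(y)|^2\,d\mu\,d\mu\ge\iint\|x-y\|\,d\mu\,d\mu$. Together
with the Hilbert-valued inequality $\gamma_PD_2\le\En_2$, this gives
$K_{1/2}(E)\le C\sqrt{\log n}$. For large $n$, a $3$-regular expander on
$n$ or $n-1$ vertices embeds isometrically into $\ell_\infty^n$ and has
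mean distance at least $c\log n$. Hence
$K_{1/2}(\ell_\infty^n)\ge c\sqrt{\log n}$.
\end{proof}

\section{The characterization of Property $(H)$}\label{sec:H}

The Euclidean factors needed in Section~\ref{sec:discs} can be found
inside any infinite-dimensional space, by Dvoretzky's theorem. To
assemble the resulting maps we follow the pasting method of \cite{CWZ}.
It rests on Minty's theorem \cite{Minty}: a $\frac12$-H\"older map from
a subset of a metric space into a Hilbert space extends to the whole
metric space with the same constant.

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Clearly (1) implies (2), and (3) is equivalent to (4) by
Lemma~\ref{lem:expanders}. Under (2) or (5), we have a paving $(V_k)$
and maps $F_k:S_{V_k}\to S_{\ell_2^{\dim V_k}}$ of nonzero degree with a
common modulus. Hence there is $L$ such that
$|F_k(u)-F_k(v)|^2\le\frac12+L^2\|u-v\|$ for all $k,u,v$.
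Lemma~\ref{lem:lower} gives condition (b) of Lemma~\ref{lem:expanders}
for maps into $\bigcup_kV_k$, and by density for maps into $X$. This
proves (4).

Suppose now that $K=K_{1/2}(X)<\infty$. We first construct the paving.
Let $(x_k)$ be dense in $X$, and put $V_0=\{0\}$. Given $V_{k-1}$,
choose a finite-dimensional subspace $G\supset V_{k-1}+\R x_k$ with
$\dim G\ge\dim V_{k-1}+2$. Choose $u_k\in S_G$ at distance one from
$V_{k-1}$, and $\xi\in S_{X^*}$ with $\xi(u_k)=1$. Put
$E=G\cap\ker\xi$. Since $K_{1/2}(E)\le K$, Proposition~\ref{prop:disc}
gives an integer $m$ and an embedding $\Theta$ into
$B_{E\oplus\ell_2^m}$ with constant $CK$.

Intersecting the kernels of finitely many functionals that almost norm
$E$, we find a closed subspace $X_0\subset\ker\xi$ of finite codimension
such that $\|x\|\le2\|x+y\|$ for $x\in E$ and $y\in X_0$. By Dvoretzky's
theorem there is a linear map $U:\ell_2^m\to X_0$ with
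$|w|\le\|Uw\|\le2|w|$. Put $V_k=G+U(\ell_2^m)$. The map
$(x,w)\mapsto(x+Uw)/3$ is an isomorphism of $E\oplus\ell_2^m$ onto
$V_k\cap\ker\xi$. Its norm is at most $1$, and the norm of its inverse
is at most $9$. Compose it with $\Theta$ and apply
Lemma~\ref{lem:sphere}. With $d_k=\dim V_k$ and
$H_k=\ell_2^{d_k}\subset\ell_2$, we obtain maps
\[
 F_k,\beta_k:S_{V_k}\to S_{H_k},
 \qquad \Lip_{1/2}(F_k),\ \Lip_{1/2}(\beta_k)\le CK.
\]
The maps $F_k$ are homeomorphisms, which proves (5). The map $\beta_k$
equals $e_1$ at distance at least $\frac18$ from $u_k$. After a
reflection fixing $e_1$, we may assume that it has degree one.

We next paste the maps $\beta_k$. Let
$O_k=\{v\in S_X:\|v-u_k\|<\frac14\}$. These caps are at mutual distance
at least $\frac12$, and $O_l\cap V_k=\emptyset$ for $l>k$. The map equal
to $\beta_k$ on $S_{V_k}$ and to $e_1$ on $S_X\setminus O_k$ is well
defined and has $\Lip_{1/2}\le CK$. By Minty's theorem, followed by the
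nearest point projection onto $B_{H_k}$, it extends to a map
$b_k:S_X\to B_{H_k}$ with the same constant. Put
\[
 \psi_k=\frac{b_k+(1-|b_k|)e_{d_k+1}}{\bigl|b_k+(1-|b_k|)e_{d_k+1}\bigr|}.
\]
The denominator is at least $1/\sqrt2$, so $\Lip_{1/2}(\psi_k)\le CK$.
Moreover, $\psi_k=\beta_k$ on $S_{V_k}$ and $\psi_k=e_1$ outside $O_k$.

Define $\psi=\psi_k$ on $O_k$ for each $k$, and $\psi=e_1$ on the rest
of $S_X$. Two points at distance less than $\frac12$ cannot lie in
different caps, so at both of them $\psi$ agrees with a single $\psi_k$.
Hence $\Lip_{1/2}(\psi)\le CK$.

On $S_{V_k}$, the maps $\psi$ and $\beta_k$ differ only on the caps
$O_l$ with $l<k$. There both take values in $\ell_2^{d_{k-1}+1}$, which
is a proper subspace of $H_k$. Thus $\psi(S_{V_k})\subset S_{H_k}$.
Furthermore, the nonempty open set
$S_{H_k}\setminus\ell_2^{d_{k-1}+1}$ has the same preimage under the two
maps, and they agree on that preimage. They therefore have the same
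degree. This proves (1).

It remains to check optimality. If maps as in (1), (2) or (5) have
$\Lip_\theta\le L$, then $K_\theta(X)\le5L$ by Lemma~\ref{lem:lower} and
density. The chain on $\{0,1\}^n\subset\ell_1$ which flips one random
coordinate has gap $2/n$. The inclusion map has $\En_{2\theta}=1$ and
$D_{2\theta}\ge(n/2)^{2\theta}$. Hence $K_\theta(\ell_1)=\infty$ for
$\theta>\frac12$, while $K_{1/2}(\ell_1)=1$.
\end{proof}

\subsection{Permanence properties}

\begin{proof}[Proof of Corollary~\ref{cor:permanence}]
Case (a) holds because \eqref{eq:K} involves only finitely many vectors.
In case (b), a coarse embedding is bounded on pairs at distance at most
one, and preimages of balls of a given radius have uniformly bounded
diameter. After rescaling, it therefore carries weakly embedded
expanders in $Y$ to weakly embedded expanders in $X$. In the other two
cases we verify Lemma~\ref{lem:expanders}(b), so all chains have gap at
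least $\frac12$.

For (c) we argue as in \cite[Appendix]{Ozawa}. If the condition fails
for $Y$, there are chains and maps $f_n$ with $\E f_n=0$,
$\E\|f_n\|=1$ and $\En_1(f_n)\to0$. By \eqref{eq:L1},
$\E\bigl|\|f_n\|-1\bigr|\to0$. Hence there are $S_Y$-valued maps $g_n$
with $\E\|g_n-f_n\|\to0$. They satisfy $\En_1(g_n)\to0$ and
$\liminf D_1(g_n)\ge1$. Let $\phi:S_Y\to X$ be a uniform embedding. It
is bounded, since points of $S_Y$ are joined in $S_Y$ by paths of
bounded length. So $\En_1(\phi\circ g_n)\to0$, and hence
$D_1(\phi\circ g_n)\to0$. Uniform continuity of $\phi^{-1}$ now gives
$D_1(g_n)\to0$, a contradiction.

For (d), let $q:Y\to Y/X$ be the quotient map, and let $A$ be a constant
in Lemma~\ref{lem:expanders}(b) for both $X$ and $Y/X$. Let $f:I\to Y$
satisfy $\E f=0$. Then $\E\|qf\|\le D_1(qf)\le A\En_1(f)$. Choose
$g:I\to X$ with $\|f-g\|\le2\|qf\|$ pointwise. Then
$\En_1(g)\le(1+4A)\En_1(f)$, and
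\[
 D_1(f)\le D_1(g)+4A\En_1(f)\le(5A+4A^2)\En_1(f).\qedhere
\]
\end{proof}

\section{Property $(H)$ without a Hilbert embedding of the sphere}
\label{sec:example}

Our example is a space of James type, modeled on the interpolation
spaces of Pisier and Xu \cite{PX}. Let $\J_0$ be the space of eventually
constant real sequences $(x(n))_{n\ge0}$ with $x(0)=0$. Call a family of
pairs $(a_l,b_l)$ of nonnegative integers \emph{nonoverlapping} if
$a_1\le b_1\le a_2\le b_2\le\cdots$. For an integer $t\ge1$, put
\[
 \|x\|_{(t)}=\max\sum_{l=1}^t|x(b_l)-x(a_l)|,
\]
the maximum being over nonoverlapping families. These are norms, and
$\|x\|_{(2t)}\le2\|x\|_{(t)}$. Let $\J$ be the completion of $\J_0$
under
\[
 \|x\|=\sum_{k\ge0}2^{-k/2}\|x\|_{(2^k)}.
\]
It is separable and infinite-dimensional.

\subsection{A Poincar\'e inequality for the variation norms}

\begin{lemma}\label{lem:variation}
Let $P$ be a chain with $\gamma_P>0$, and let $f:I\to\J_0$ satisfy
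$\E f=0$. For all integers $t,M\ge1$,
\[
 \E\|f\|_{(t)}\le\frac{2t}M\,\E\|f\|_{(M)}
 +\frac{10}{\gamma_P}\sum_{i,j}\pi_ip_{ij}\|f(i)-f(j)\|_{(M)}.
\]
\end{lemma}

\begin{proof}
Put $m(x)=\|x\|_{(M)}/M$, and call a pair $(a,b)$ \emph{large} for $x$
if $|x(b)-x(a)|>m(x)$. A nonoverlapping family contains fewer than $M$
large pairs.

We first choose a partition of the integers that is common to all
$f(i)$. Set $n_0=0$. Let $n_l$ be the least $b>n_{l-1}$ such that
\[
 \pi\{i:[n_{l-1},b]\text{ contains a large pair for }f(i)\}>\tfrac12,
\]
if there is one. Each $i$ is counted for fewer than $M$ values of $l$,
so the process stops at some $n_L$ with $L<2M$. Consider the blocks
$B_l=[n_l,n_{l+1})$, $0\le l\le L$, where $n_{L+1}=\infty$. Define
\[
 d_l(x)=x(n_l)-x(n_{l-1})\quad(l\ge1),
 \qquad
 g_l(x)=\max\sum_{(a,b)}\bigl(|x(b)-x(a)|-m(x)\bigr),
\]
where the maximum is over nonoverlapping, possibly empty, families in
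$B_l$. Thus $g_l\ge0$. By the choice of the $n_l$, each function
$g_l\circ f$ vanishes on a set of measure at least $\frac12$.

We claim that
\begin{equation}\label{eq:split}
 \|x\|_{(t)}\le\sum_l|d_l(x)|+2\sum_lg_l(x)+2t\,m(x).
\end{equation}
Take a nonoverlapping family of $t$ pairs. If one of them has
$a\in B_l$ and $b\in B_{l'}$ with $l<l'$, use
\[
 |x(b)-x(a)|\le|x(a)-x(n_l)|+\sum_{l<s\le l'}|d_s(x)|+|x(b)-x(n_{l'})|.
\]
Each $d_s$ occurs at most once. The pairs $(n_{l'},b)$, together with
the original pairs contained in one block, form a nonoverlapping family.
The pairs $(n_l,a)$ lie in distinct blocks, and so form a second one.
Each of the two families has at most $t$ pairs, all within blocks, and
so contributes at most $\sum_lg_l(x)+t\,m(x)$. This proves
\eqref{eq:split}.

Next, the maxima defining the $g_l(x)$ are attained on families of large
pairs, and these have fewer than $M$ members in total. Testing $g_l(y)$
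on the same families gives
\[
 \sum_l\bigl(g_l(x)-g_l(y)\bigr)_+
 \le\|x-y\|_{(M)}+M|m(x)-m(y)|\le2\|x-y\|_{(M)}.
\]
Therefore
\begin{equation}\label{eq:lip}
 \sum_l|g_l(x)-g_l(y)|\le4\|x-y\|_{(M)},
 \qquad
 \sum_l|d_l(x)-d_l(y)|\le2\|x-y\|_{(M)},
\end{equation}
where the second bound uses $L<2M$. A real function $g$ on $I$ satisfies
$\E|g|\le D_1(g)$ if it has mean zero, and also if it vanishes on a set
of measure at least $\frac12$. This applies to every $d_l\circ f$ and
every $g_l\circ f$. Averaging \eqref{eq:split} and using \eqref{eq:L1}
and \eqref{eq:lip} completes the proof.
\end{proof}

\subsection{Proof of the separation theorem}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Apply Lemma~\ref{lem:variation} with $t=2^k$ and $M=2^{k+6}$, multiply
by $2^{-k/2}$, and sum over $k$. Since
$\sum_k2^{-k/2}\|x\|_{(2^{k+6})}\le8\|x\|$, we obtain
\[
 \E\|f\|\le\frac14\E\|f\|+\frac{80}{\gamma_P}\En_1(f)
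 \qquad(\E f=0).
\]
As $D_1(f)\le2\E\|f\|$, translation and density give
$K_{1/2}(\J)\le15$. By Theorem~\ref{thm:main}, $\J$ has Property~$(H)$.

For the second assertion we use the interlacing argument of Raynaud
\cite{Raynaud} and Kalton \cite{Kalton}. Put
$\sigma=\sum_{j\ge0}2^{-j/2}$. For a set $A=\{a_1<\dots<a_k\}$ of
positive integers, let
\[
 x_A=\frac1{\sigma k}\sum_{l=1}^k\mathbf 1_{[a_l,\infty)}.
\]
This sequence increases from $0$ to $1/\sigma$, so $x_A\in S_{\J}$. Let
$B=\{b_1<\dots<b_k\}$. If $a_k<b_1$, then $\|x_A-x_B\|\ge1/\sigma$. If
$a_1<b_1<a_2<\dots<a_k<b_k$, then
$\sigma\|x_A-x_B\|_{(t)}\le\min\{t/k,2\}$, and hence
$\|x_A-x_B\|\le Ck^{-1/2}$.

Suppose that $\phi$ is a uniform embedding of $S_{\J}$ into a Hilbert
space. It is bounded. Take iterated limits along a free ultrafilter on
the positive integers, with the largest index innermost. Let $\zeta$ be
the iterated weak limit of $\phi(x_A)$, and let $s$ be the iterated
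limit of $|\phi(x_A)|^2$. The inner product is separately weakly
continuous. Hence the iterated limit of $|\phi(x_A)-\phi(x_B)|^2$ equals
$2s-2|\zeta|^2$ for each of the two orderings of $A\cup B$ above. For
the first ordering, this number is bounded below by a positive constant
independent of $k$, because $\phi^{-1}$ is uniformly continuous. For the
second, it tends to zero as $k\to\infty$, because $\phi$ is uniformly
continuous. This is a contradiction.
\end{proof}

\end{document}
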